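# Nonperturbative Algebraic Quantum Field Theory: the φ⁴ Model on Three-Dimensional Globally Hyperbolic Spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the $\varphi^4$ quantum field theory at arbitrary positive coupling on every three-dimensional globally hyperbolic spacetime whose Cauchy surfaces have finite genus. No symmetry or analyticity of the metric is assumed. Bogoliubov's relative $S$-matrices are obtained as unitary operators. They satisfy causal factorization and the Schwinger–Dyson relation, and the Epstein–Glaser series is their asymptotic expansion. Within a fixed spatial topology, they depend only on the local geometry. The construction is carried out in real time. Finitely many orders of causal perturbation theory define an effective Hamiltonian at each length scale. The flows in time and in scale commute up to a high power of the scale, and a stability estimate makes this error summable.

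## 1. Motivations and plan

Perturbative algebraic quantum field theory [1–5] assigns an interacting theory to every globally hyperbolic spacetime. Its central objects, the local $S$-matrices, are formal power series, and one would like to know whether they are the expansions of actual operators. Buchholz and Fredenhagen [6] encoded their relations in a C\*-algebra, which turns the question into a search for physically meaningful representations. Witten [7] has pointed to the lack of rigorous results on curved spacetimes even for superrenormalizable theories.

In two dimensions there are results on $P(\varphi)_2$ with variable coefficients [8, 9] and on de Sitter space [10], and on the sine-Gordon $S$-matrix [11]. In three dimensions the $\varphi^4$ model was constructed on Minkowski space by Hamiltonian and Euclidean methods [12, 13], and its Euclidean measure exists on compact Riemannian manifolds [14]. A generic Lorentzian metric, however, has neither a conserved energy nor a Euclidean section. Moreover, the fields of $\varphi^4_3$ at sharp time are not in the Fock representation. To our knowledge, no nonperturbative construction of an interacting field on generic three-dimensional spacetimes has been given.

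Our construction is a real-time counterpart of the comparison, made in [1], between causal perturbation theory and Wilson's flow. Switch the interaction off smoothly in a strip of width $\ell$ around the time $\tau$. The derivatives of the formal $S$-matrix with respect to $\tau$ and $\ell$ are local at scale $\ell$, and they form a flat connection. Truncated at order $N$, the connection has curvature $O(\ell^{N-6})$ on vectors whose free energy is not much larger than $1/\ell$. The main task is to prove that parallel transport stays among such vectors. This is where positivity of the quartic coupling enters.

Several ingredients are borrowed. Smooth switching as a substitute for the Schrödinger equation goes back to Bogoliubov and Shirkov [15]; see also [16]. Our stability bound follows the pattern of Barashkov and Gubinelli [17], which we apply to the Husimi measure of an arbitrary vector by means of Föllmer's drift [18]. Higher energy estimates are obtained by differentiating in time, as for hyperbolic equations [19].

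Section 2 fixes the setting and states the Main Theorem. Section 3 gives energy bounds for observables at scale $\ell$, and Section 4 proves stability. Section 5 contains the a priori estimate for the flow. In Section 6 the cutoff is removed.

## 2. Definitions, initial constructions and outlook

Until Corollary 2.1, $M$ is an oriented and time oriented globally hyperbolic spacetime of dimension three with compact Cauchy surfaces. A *temporal function* $t$ is a smooth function with timelike gradient, increasing to the future, whose level sets are Cauchy surfaces. It splits $M$ as $\mathbb R\times\Sigma$ with metric $\beta^2dt^2-\gamma_t$.

We use two geometric facts [20]. Every smooth spacelike Cauchy surface is a level set of a temporal function. If a compact set does not meet the causal past of another, then such a surface has the first in its future and the second in its past.

### 2.1 The free field

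The free equation is $\Box\varphi=0$; mass and curvature terms will be part of the interaction. Choose a pure Hadamard state $\omega$ with pseudodifferential Cauchy data [21]. Its one-particle space $\mathfrak h$ consists of complex solutions with
$$\partial_tf=-iZ(t)f,\qquad \|f\|^2=2\langle f(t),\operatorname{Re}Z(t)f(t)\rangle_{L^2(\beta^{-1}d\mathrm{vol}_{\gamma_t})}.$$
Here $Z(t)\in\Psi^1(\Sigma)$ is elliptic and equal to its transpose, $\operatorname{Re}Z>0$, and $Y=\operatorname{Im}Z\in\Psi^0(\Sigma)$. Both $\operatorname{Re}Z$ and $Y$ commute with complex conjugation. (In [21] the first equation holds modulo a smoothing operator. The map from initial data to $f(t)$ has index zero and is injective by positivity of the norm, so the error can be absorbed in $Z$.)

Let $h(\tau)$ be the positive operator on $\mathfrak h$ which acts on $f(\tau)$ as $\operatorname{Re}Z(\tau)$. By Egorov's theorem it acts on $f(t)$ as an operator $h_{\tau,t}\in\Psi^1$, smooth in $(\tau,t)$. On Fock space put
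$$H=H(\tau)=d\Gamma(h(\tau)),\qquad \Lambda=1+\ell H,\qquad \mathcal D=\bigcap_r D(H^r).$$
Derivatives of $H$, and their repeated commutators with $H$, are second quantizations of first order operators. Each such operator $B$ satisfies $\|\Lambda^s\,\ell B\,\Lambda^{-s-1}\|\le C_s$.

The norms $\|\Lambda^r\psi\|$ for different times or temporal functions are equivalent. Two states of the above kind differ by a Bogoliubov transformation with smoothing off-diagonal part. Their Fock spaces are therefore identified by a unitary which preserves these norms up to equivalence.

### 2.2 The perturbative input

Fix time ordered products as constructed by Hollands and Wald [3–5], and write $\mathbf S(V)=T e^{-i\int V}$ for the formal $S$-matrix. We use the following properties.

- The products are locally covariant, unitary and causally factorizing, and they have a Wick expansion.
- Under constant rescalings of the metric they are homogeneous up to polynomials in the logarithm of the scale.
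- For a smooth family of metrics, the coefficients of the Wick expansion are distributions in the parameters and the points jointly. The spacetime components of a covector in their wave front set never lie all in the closed forward cone or all in the closed backward cone. (This follows from axiom T4 of [4]. It is stated there for one parameter; the number of parameters plays no role in the construction.)
- The field equation holds: $T\big(\int f(\Box\varphi+V'(\varphi))\,e^{-i\int V}\big)=0$.

In three dimensions the two-point function of $\omega$ has no logarithmic term. Near the diagonal it is a smooth multiple of the inverse geodesic distance, with the usual $i0$ prescription, plus a smooth function.

### 2.3 The Main Theorem

An interaction $V=\sum_{j=0}^4g_j\varphi^j$ with smooth real coefficients is *stable* if $g_4>0$ everywhere. An example is $g\varphi^4+\frac12(m^2+\xi R)\varphi^2$ with any $g>0$ and any real $m^2,\xi$. A compactly supported $F$ of the same form is *admissible* if $V+F$ is stable.

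**Main Theorem.** *Let $V$ be stable. There are unitaries $S_V(F)$ on a separable Hilbert space, indexed by the admissible $F$, with $S_V(0)=1$ and the following properties.*

**S1. Causality.** *If $\operatorname{supp}F_1$ does not meet the causal past of $\operatorname{supp}F_3$, and all arguments are admissible, then*
$$S_V(F_1+F_2+F_3)=S_V(F_1+F_2)\,S_V(F_2)^{-1}S_V(F_2+F_3).$$

**S2. Field equation.** *For real $\varphi_0\in C_c^\infty(M)$ we have $S_V(F^{\varphi_0})=S_V(F)$, where*
$$V+F^{\varphi_0}=(V+F)(\varphi+\varphi_0)+\varphi\Box\varphi_0+\tfrac12\varphi_0\Box\varphi_0 .$$

**S3. Continuity.** *$S_V(F)$ is strongly continuous along smooth families of admissible $F$ with common compact support.*

**S4. Independence.** *Up to unitary equivalence, $S_V$ does not depend on the Hadamard state, the temporal function, the initial surface or the regularization used below.*

**S5. Local covariance.** *Let $\Sigma\subset M$ and $\Sigma'\subset M'$ be spacelike Cauchy surfaces, and let $B\subset\Sigma$, $B'\subset\Sigma'$ be open. Let $\iota:D(B)\to D(B')$ be an isometry of the Cauchy developments which preserves both orientations and carries $V$ to $V'$. Assume that $\iota|_B$ extends to a diffeomorphism $\Sigma\to\Sigma'$. Then for each compact $K\subset D(B)$ there is a unitary which carries $S_V(F)$ to $S_{V'}(\iota_*F)$ for all $F$ supported in $K$.*

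**S6. Asymptotic expansion.** *Let $\chi\in C_c^\infty(M)$ equal $1$ on a slab between two Cauchy surfaces. For each $n$ there are unit vectors $\Omega_\lambda$ with the following property. For all admissible $F_j$ supported inside the slab and all signs, as $\lambda\downarrow0$,*
$$\Big\langle\Omega_\lambda,\prod_jS_{\lambda V}(\lambda F_j)^{\pm1}\Omega_\lambda\Big\rangle=\omega\Big(\prod_j\big[\mathbf S(\lambda\chi V)^{-1}\mathbf S(\lambda\chi V+\lambda F_j)\big]^{\pm1}\Big)+O(\lambda^{n+1}),$$
*where the formal series on the right is truncated at order $n$.*

By S1, the von Neumann algebras generated by the $S_V(F)$ in spacelike separated regions commute. S1 and S2 are the relations of [6], for perturbations that keep the quartic coupling positive.

**Corollary 2.1.** *Let the Cauchy surface of a three-dimensional globally hyperbolic spacetime be diffeomorphic to an open subset of a closed oriented surface. For every stable $V$ there is a net of von Neumann algebras on this spacetime, generated by unitaries $S_V(F)$ which satisfy S1–S3. On each compact region the net is isomorphic to one given by the Main Theorem.*

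### 2.4 The connection

We write the interaction as $\lambda V$ with $0<\lambda\le1$. Since $V$ is arbitrary, this is no restriction; $\lambda$ matters only for S6. The symbol $\ell^{c-0}$ stands for $\ell^{c-\epsilon}$ for every $\epsilon>0$. Constants in $\lesssim$ are independent of $\ell$ and $\lambda$. They are uniform on compact time intervals and on compact smooth families of temporal functions and interactions.

Let $\theta$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put $\theta_{\tau,\ell}=\theta((t-\tau)/\ell)$, where $t$ may depend on a further parameter $s$. Cut $V$ off in the far past, and for $x\in\{\tau,\ell,s\}$ define
$$i\,\big(\partial_x\mathbf S(\lambda\theta_{\tau,\ell}V)\big)\,\mathbf S(\lambda\theta_{\tau,\ell}V)^{-1}=\sum_{\nu\ge1}\lambda^\nu K^x_\nu .\tag{2.1}$$
The $K^x_\nu$ are hermitian. By causal factorization they are advanced products: one vertex carries $\partial_x\theta_{\tau,\ell}$, and the other $\nu-1$ lie in its causal future. Hence they depend only on the data in the strip $|t-\tau|\le\ell$. The formal series (2.1) satisfy
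$$\partial_xK^{x'}-\partial_{x'}K^x+i[K^x,K^{x'}]=0.\tag{2.2}$$
From now on we fix $N\ge40$, and $K^x$ denotes the finite sum over $\nu\le N$.

## 3. Observables at scale $\ell$

A *leg of order $d$* is an operator $L=\sum_{j\le d}\ell^jL_j$, where $L_j\in\Psi^j(\Sigma)$ depends smoothly on $(\tau,(t-\tau)/\ell,\ell)$ and $L_0$ commutes with complex conjugation. The field $L\varphi$ is obtained by applying $L$ to the mode functions $f(t)$, and $\bar L$ to their conjugates. Below, $\Gamma$ denotes a closed conic neighbourhood of the forward cone, chosen locally in $M$.

**Definition 3.1.** A *local family of weight $\nu$* is an operator
$$A=\ell^{\nu-3}\int d\sigma\int_\Sigma dx\,A(z,\sigma),\qquad z=(\tau+\ell\sigma,x),$$
where $A(z,\sigma)$ is a finite sum of normal ordered terms
$$\int k(z,\sigma,\ell;y_1,\dots,y_n):\!\Phi_1(y_1)\cdots\Phi_n(y_n)\!:dy,\qquad\Phi_i(y)=\ell^{1/2}(L_i\varphi)(z+\ell y).$$
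The kernels have bounded support in $(\sigma,y)$. Their Fourier transforms in $y$ satisfy
$$|\partial_\sigma^j\partial_z^\alpha\hat k(p)|\lesssim\ell^{-0}\langle p\rangle^{\mu_0+|\alpha|}\quad\text{for all }j,\alpha,\tag{3.1}$$
and these derivatives decay rapidly in a conic neighbourhood of $\Gamma^n\cup(-\Gamma)^n$. The *order* of $A$ is the largest value of $\mu_0+\sum_id_i$ among its terms.

A family of weight one is *elementary* if it is a finite sum of terms
$$\int d\sigma\,dx\;w(\sigma,x):\!\prod_{i\le n}(L_i\varphi)(\tau+\ell\sigma,x)\!:\ ,\qquad n\le4,\tag{3.2}$$
where $w$ has bounded support in $\sigma$ and bounded derivatives in $(\tau,\sigma,x)$.

We call $\ell\partial_\tau A$ the *fast* derivative, and $\dot A=\partial_\tau A-i[H,A]$ the *slow* derivative.

**Lemma 3.2.** *The operators $(\ell\partial_\ell)^jK^x_\nu$ are local families of weight $\nu$, and their order is bounded in terms of $\nu$ alone. For $\nu=1$ they are elementary, with all $L_i=1$. Both derivatives preserve the weight and the property of being elementary. The fast derivative preserves the order, and the slow derivative raises it by at most one.*

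*Proof.* Work in a finite atlas. At the distinguished vertex $x_1$ insert $1=\ell^{-3}\int\zeta_0((x_1-z)/\ell)\,dz$ with a test function $\zeta_0$. All vertices then lie within $O(\ell)$ of $z$.

In the coordinates $y$ the metric is $\ell^2g(z+\ell y)$. Both $g(z+\ell y)$ and the rescaled two-point function $\ell\,\omega_2(z+\ell y,z+\ell y')$ are smooth families in $(z,\ell)$ through $\ell=0$. By almost homogeneous scaling, each advanced product is a power of $\ell$ times a polynomial in $\log\ell$. The coefficients of this polynomial are linear combinations of advanced products for finitely many constant multiples of $g(z+\ell y)$. A vertex $\varphi^j$ contributes $\ell^{3-j/2}=O(\ell)$, the factor $\partial_x\theta_{\tau,\ell}$ contributes $\ell^{-1}$, and $\ell^{-3}dz=\ell^{-2}d\sigma\,dx$. This gives the weight.

The wave front condition of Section 2.2 is preserved by operator products [3]. Consider the joint Fourier transform of a kernel in $(z,\ell,y)$, localized near $\ell=0$. It is polynomially bounded. It decays rapidly for $p$ near $\Gamma^n\cup(-\Gamma)^n$, and also where the variables dual to $(z,\ell)$ exceed $C|p|$. Transforming back in $(z,\ell)$ gives (3.1) for $j=0$. The variable $\sigma$ enters only through smooth factors such as $\theta(\sigma+y^0)$, and $\ell\partial_\ell$ changes only these factors. So neither $\partial_\sigma$ nor $\ell\partial_\ell$ raises the order.

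Smooth factors and smooth changes of the Wick ordering do not raise $\mu_0$. Suppose that, for fixed $\nu$, it were unbounded on a sequence of germs of families through the flat metric. After dilating their parameters, these germs could be placed in a single smooth family. The kernels of that family have finite order, a contradiction.

To compute $\ell\partial_\tau A$, keep $z$ fixed; the derivative then acts on the kernel as $-\partial_\sigma$. To compute $\dot A$, keep $\sigma$ fixed. The derivative then acts on the kernel as $\partial_{z^0}$, and on a leg by
$$L\mapsto\partial L+L\big(Y(t)+i(h_{\tau,t}-h_{t,t})\big),$$
where $\partial$ is taken at fixed $(t-\tau)/\ell$. No contractions arise, because $H$ preserves the particle number. Since $Y$ is real and $h_{\tau,t}-h_{t,t}\in\ell\Psi^1$, the result is a leg of order $d+1$. ∎

Let $\kappa=\ell^{-\eta'}$ with $\eta'>0$, and let $\Pi$ be the spectral projection of $\ell h(\tau)$ on $[0,\kappa]$. Write $A^\Pi$ for $A$ with all creators and annihilators restricted to $\Pi\mathfrak h$.

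**Lemma 3.3.** *Let $A$ have weight $\nu$ and order $\mu$. There is a constant $c$, depending only on the number of legs, such that*
$$\|\Lambda^sA\psi\|\lesssim\ell^{\nu-3-0}\|\Lambda^{s+\mu+c}\psi\|,\qquad s\in\mathbb N_0.\tag{3.3}$$
*There is $m'$, depending only on $\mu$ and the number of legs, such that*
$$|\langle\psi,(A-A^\Pi)\psi\rangle|\lesssim\ell^{\nu-1-0}\langle\psi,\Lambda^{m'}\psi\rangle.\tag{3.4}$$

*Proof.* Put $b=\ell h(\tau)$, and let the test function $\zeta$ equal $1$ on the supports in $y$. For a leg of order $d$ define $v_p\in\mathfrak h$ by
$$\langle v_p,f\rangle=\ell^{1/2}\int\zeta(y)e^{ipy}(Lf)(z+\ell y)\,dy .$$
For $t-\tau=O(\ell)$ we have the equivalences
$$\|b^{1/2}(1+b)^jf\|\simeq\ell^{1/2}\|\langle\ell D\rangle^jf(t)\|_{H^1},\qquad\|b^{-1/2}(1+b)^jf\|\simeq\ell^{-1/2}\|\langle\ell D\rangle^jf(t)\|_{L^2},$$
and $\ell\partial_t$ has order one in these scales. In two space dimensions, $\|u\|_\infty\lesssim\ell^{-0}\|\langle\ell D\rangle u\|_{H^1}$. Integration by parts therefore gives
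$$\|b^{-1/2}(1+b)^jv_p\|\lesssim\ell^{-0}\langle p\rangle^{j+d+1},\qquad j\in\mathbb Z,\tag{3.5}$$
$$\ell^{-2}\int_\Sigma|\langle v_p,f\rangle|^2dx\lesssim\langle p\rangle^{-2j}\|b^{-1/2}(1+b)^{j+d}f\|^2,\qquad j\ge0.\tag{3.6}$$

The left side of (3.5) also decays rapidly for $p\notin\Gamma$. For $L=1$, the norm $\|v_p\|$ does so by the microlocal spectrum condition for the rescaled two-point functions, and the weights are included by interpolation with (3.5). A general $L$ is, by Egorov's theorem, an operator on $\mathfrak h$ depending smoothly on $y^0$. Expanding it in a Fourier series in $y^0$ reduces the claim to $L=1$.

Now write $A(z,\sigma)$ as a sum of integrals of $\hat k$ against normal ordered products of the $a^*(v_{\pm p_i})$ and $a(v_{\pm p_i})$. We observe:

$(*)$ *The integrand decays rapidly in the region where all annihilator momenta are small compared with the largest creator momentum. The same holds with the roles exchanged.*

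Indeed, in that region either $p$ lies in the cone where $\hat k$ decays, or some creator momentum comparable with $|p|$ lies outside the cone allowed for $v$.

We use the elementary relations
$$\|\Lambda^sa(v)\psi\|\le\|b^{-1/2}(1+b)^{-j}v\|\,\|\Lambda^{s+j+1/2}\psi\|\quad(j\ge0),$$
$$\|a^*(v)\psi\|\le\|a(v)\psi\|+\|v\|\|\psi\|,\qquad\Lambda a^*(v)=a^*(v)\Lambda+a^*(bv).$$
Commute $\Lambda^s$ through the creators. By (3.1) and (3.5), a term in which $\Lambda^{s'}$ remains grows at most like $\langle p\rangle^{s-s'+\mu+c'}$. Outside the region $(*)$, some annihilator has momentum comparable with $|p|$. For this annihilator choose $j=s-s'+\mu+c''$, with $c''$ so large that the integral converges. This proves (3.3).

Each term of $A-A^\Pi$ has a leg with $b>\kappa$. Taking adjoints if necessary, assume that it is a creator. In the expectation value, let all creators act as annihilators on the left vector. Split every annihilator into its parts with $b\ge1$ and $b<1$.

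Suppose some annihilator has $b\ge1$. Apply the Cauchy–Schwarz inequality in $x$, and use (3.6) for this annihilator and for the distinguished creator. Each gains a factor $\ell$, because $b^{-1/2}$ is bounded on its range. The $p$-integral converges at the price of a fixed power of $\Lambda$.

Suppose all annihilators have $b<1$. By (3.5) they decay rapidly in their momenta, so by $(*)$ the integrand decays rapidly in all momenta. For the distinguished creator, (3.5) now gains $\kappa^{-j}$ for every $j$ at no cost in powers of $\Lambda$. This proves (3.4). ∎

## 4. Stability

Let $\mathcal F$ be the set of families obtained from the $(\ell\partial_\ell)^jK^x_\nu$, $\nu\le N$, by any number of fast derivatives and at most two slow derivatives. Their orders and numbers of legs are bounded in terms of $N$. Choose $m=m(N)$ so large that it bounds twice the exponent $\mu+c$ of (3.3), the exponent $m'$ of (3.4), and the powers of $\Lambda$ in the proof of Proposition 4.2, for all these families.

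Put $\delta=1/(20m)$, choose an integer $R\ge(N+1)/\delta$, and define
$$W=\lambda^{N+1}\ell^{-1}(\ell^\delta\Lambda)^R .$$
This term will be negligible on the vectors of interest. It serves to make the effective Hamiltonian self-adjoint and to dominate it at very high energies. Since $\lambda^2x^{2m}\lesssim1+\lambda^{N+1}x^R$ for $x\ge0$,
$$\lambda\Lambda^m\le1+\lambda^2\Lambda^{2m}\lesssim\ell^{9/10}(\ell^{-1}+W).\tag{4.1}$$

For $0<\eta\le\delta$ put
$$E=\ell^{-1-\eta},\qquad\varepsilon=\ell^{\eta/40}.$$
Choose $\eta'$ so small that the finitely many powers $\kappa^C$ occurring below are at most $\varepsilon^{-1}$. We write $\langle A\rangle=\langle\psi,A\psi\rangle$.

### 4.1 A decomposition of the field

**Lemma 4.1.** *Let $\psi\in\mathcal D$ be a unit vector with finitely many particles. There are random variables $X,\xi$ with values in $\Pi\mathfrak h$, where $X$ is a standard complex Gaussian, such that*
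$$\langle:\!P\!:\rangle=\mathbb E\,[\![P]\!](X+\xi),\qquad\mathbb E\|\xi(\tau)\|_{H^1}^2\lesssim\langle H\rangle .\tag{4.2}$$
*Here $P$ is any polynomial in the modes of $\Pi\mathfrak h$, and $[\![\cdot]\!]$ is Wick ordering with respect to the law of $X$. For $u=X$ or $u=\xi$, every leg $L$ and $t-\tau=O(\ell)$,*
$$\mathbb E\,|\ell^{1/2}(\ell\partial)^\alpha Lu(t,x)|^{2r}\lesssim\kappa^C\langle\Lambda^r\rangle .\tag{4.3}$$

*Proof.* In the Bargmann representation of the finitely many modes in $\Pi\mathfrak h$, the vector $\psi$ is a polynomial $G$ with values in the Fock space of the other modes. Let $\gamma$ be the standard Gaussian measure and put $\varrho=\|G\|^2$. Antinormal ordered expectation values are integrals against the Husimi measure $\varrho\gamma$. Hence $\langle:\!P\!:\rangle=\int[\![P]\!]\,\varrho\,d\gamma$.

Take Wiener measure on $[0,1]$, normalized so that the endpoint has law $\gamma$, and weight it by $\varrho$ of the endpoint. By Girsanov's theorem the path is a Brownian motion plus a drift. The drift is the martingale closed by a constant multiple of $\nabla\log\varrho$ at the endpoint [18]. Let $X$ be the endpoint of the Brownian motion and $\xi$ the integral of the drift. Then $X+\xi$ has law $\varrho\gamma$.

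The annihilator $a(e)$ acts as the derivative $\partial_e$, and $|\partial_e\varrho|\le\|G\|\|\partial_eG\|$. By Jensen's inequality,
$$\mathbb E|\langle e,\xi\rangle|^2\lesssim\int\frac{|\partial_e\varrho|^2}{\varrho}\,d\gamma\le\langle a^*(e)a(e)\rangle .$$
Multiply by the eigenvalues of $h(\tau)$ and sum over an eigenbasis. This gives the second part of (4.2).

Finally $\mathbb E|\langle v,X+\xi\rangle|^{2r}=\|a^*(v)^r\psi\|^2$. If $v$ represents the point evaluation in (4.3), then $\|v\|+\|b^{-1/2}v\|\lesssim\kappa^C$ by the Sobolev inequality used above. This proves (4.3) for $X+\xi$. The vacuum case gives it for $X$, and hence it holds for $\xi$. ∎

Put
$$\xi_0=2\operatorname{Re}\xi(\tau),\qquad q=\mathbb E\|\xi_0\|_4^4,\qquad\mathcal Z=\lambda q+\langle H+W+E\rangle .$$

### 4.2 Form bounds

**Proposition 4.2.** *Let $A\in\mathcal F$ have weight $\nu$, and let $\ell$ be small.*

1. *If $\nu=1$, then $\lambda|\langle A\rangle|\lesssim\mathcal Z$.*
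2. *If $\nu=1$ and all $L_i=1$, then $\lambda\langle A\rangle=\lambda\,\mathbb E\int\bar w\,\xi_0^4\,dx+O(\varepsilon\mathcal Z)$. Here $\bar w=\int w\,d\sigma$ is formed from the quartic term in (3.2).*
3. *If $\nu\ge2$, then $\lambda^\nu|\langle A\rangle|\lesssim\varepsilon\mathcal Z$.*

*Proof.* By (4.1), any error of the form $\lambda\ell^{-3/4}\langle\Lambda^m\rangle$ is $O(\varepsilon\mathcal Z)$. The case $\nu\ge3$ thus follows from (3.3). For $\nu\le2$, (3.4) allows us to replace $A$ by $A^\Pi$ and to apply Lemma 4.1.

*Weight one.* Fix $t=\tau+\ell\sigma$, and put $X_i=2\operatorname{Re}L_iX(t)$ and $\xi_i=2\operatorname{Re}L_i\xi(t)$. Since $L_{i,0}$ is real,
$$\xi_i=L_{i,0}\xi_0+\rho_i,\qquad\|\rho_i\|_2\lesssim\kappa^C\ell\|\xi(\tau)\|_{H^1},\qquad\|\xi_i\|_{H^1}\lesssim\kappa^C\|\xi(\tau)\|_{H^1}.$$
Hölder's inequality, (4.2) and (4.3) give
$$\mathbb E\|\rho_i\|_4^4\le(\mathbb E\|\rho_i\|_2^2)^{3/4}(\mathbb E\|\rho_i\|_{10}^{10})^{1/4}\lesssim\kappa^C\ell^{-1/2}\langle\Lambda^5\rangle .\tag{4.4}$$
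The operator $L_{i,0}$ is bounded on $L^4$. So $\lambda\,\mathbb E\|\xi_i\|_4^4\lesssim\mathcal Z$.

Expand $[\![\prod(X_i+\xi_i)]\!]$ by the binomial formula. The term with only $X$'s has mean zero. The term with four $\xi$'s is $O(\mathcal Z)$ after multiplication by $\lambda$. If all $L_i=1$, it equals $\lambda\,\mathbb E\int w\xi_0^4+O(\varepsilon\mathcal Z)$, by (4.4) and Young's inequality. For the mixed terms, with indices suppressed,
$$\Big|\int w[\![X^3]\!]\xi\Big|\lesssim\|[\![X^3]\!]\|_{H^{-1}}\|\xi\|_{H^1},$$
$$\Big|\int w[\![X^2]\!]\xi^2\Big|\lesssim\|[\![X^2]\!]\|_{W^{-1,4}}\|\xi\|_{H^1}\|\xi\|_4,$$
$$\Big|\int wX\xi^3\Big|\lesssim\|X\|_{C^{-3/5}}\|\xi\|_{H^1}^{3/5}\|\xi\|_4^{12/5}.$$
The last line follows by interpolating $\xi^3$ between $L^1$ and $W^{1,1}$.

The Gaussian factors satisfy, for every $r<\infty$,
$$\mathbb E\|[\![X^3]\!]\|^2_{H^{-1}}\lesssim\kappa^C\ell^{-1},\qquad\mathbb E\|[\![X^2]\!]\|^r_{W^{-1,4}}+\mathbb E\|X\|^r_{C^{-3/5}}\lesssim\kappa^C .\tag{4.5}$$
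To see this, replace $\Pi$ by a smooth spectral cutoff equal to $1$ on $[0,\kappa]$. The original Wick products are conditional expectations of the new ones, so this can only increase the moments. The covariances are now pseudodifferential operators of order $-1$, with kernels bounded by $\kappa^C(\operatorname{dist}+\ell)^{-1}$. In two dimensions the cube of this kernel, integrated against the logarithmic kernel of $(1-\Delta)^{-1}$, is $O(\kappa^C\ell^{-1})$. Its square gives $(1-\Delta)^{-1/2}[\![X^2]\!]$ a pointwise variance $O(\kappa^C)$. The Littlewood–Paley block of $X$ at frequency $2^j$ has pointwise variance $O(\kappa^C2^j)$. Hypercontractivity now gives (4.5).

By Young's inequality, the expectation of each mixed term is at most a constant times
$$\varepsilon\,\mathbb E\|\xi(\tau)\|_{H^1}^2+\varepsilon\sum_i\mathbb E\|\xi_i\|_4^4+\varepsilon^{-2}\ell^{-1}+\varepsilon^{-10}.$$
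The last two summands are $O(\varepsilon E)$. Monomials with $n<4$ are covered by the same estimates, with some $\xi_i$ replaced by $1$, and contribute $O(\varepsilon\mathcal Z)$. This proves 1 and 2.

*Weight two.* The constant term is $O(\ell^{-1-0})=O(\varepsilon E)$. In the other terms, the part containing only $X$'s has mean zero. Let $\|u\|_z$ be the sum of fixed high Sobolev norms, on the cell, of the functions $y\mapsto\ell^{1/2}\operatorname{Re}(L_iu)(z+\ell y)$. What remains of $A^\Pi(z,\sigma)$ is bounded by $\kappa^C\|\xi\|_z$ times a polynomial in $\|X\|_z$ and $\|\xi\|_z$.

Each derivative $\ell\partial$, and each $\ell^jL_j$ with $j\ge1$, gains a factor $\ell$ in $L^2$ relative to $H^1$. Therefore
$$\int_\Sigma\|\xi\|_z^2\,dx\lesssim\ell\,\big(\|\xi_0\|_2^2+\kappa^C\ell^2\|\xi(\tau)\|^2_{H^1}\big).$$
By Cauchy–Schwarz and (4.3), the remainder in $\lambda^2\langle A\rangle$ is at most a constant times
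$$\lambda^2\kappa^C\ell^{-1/2}\langle\Lambda^m\rangle^{1/2}\big(q^{1/4}+\ell\langle H\rangle^{1/2}\big)\lesssim\varepsilon\lambda q+\varepsilon\langle H\rangle+\lambda\varepsilon^{-2}\ell^{-2/3}\langle\Lambda^m\rangle .$$
This is $O(\varepsilon\mathcal Z)$. ∎

## 5. The flow in real time

A *path* is a smooth function $\tau\mapsto\ell(\tau)$ whose derivatives of all positive orders are $O(\ell^{1-0})$. Along a path we solve
$$i\partial_\tau\psi=(K+W)\psi,\qquad K=K^\tau+\ell'K^\ell .\tag{5.1}$$
By (3.3), $K$ and its derivatives have lower order than $W$ in the scale of powers of $\Lambda$. Thus $K+W$ is self-adjoint on $D(\Lambda^R)$, its powers define the same scale, and its derivatives are relatively bounded in that scale. Kato's theorem [22] gives a unitary propagator which preserves $\mathcal D$. On $\mathcal D$ it is smooth in time and in parameters.

Define
$$\hat H=H+K+W+E,\qquad\nabla=\frac d{d\tau}-iH,\qquad DA=[\nabla,A].$$
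After multiplying $\psi$ by a phase, (5.1) reads $i\nabla\psi=\hat H\psi$.

For $K_1^\tau$, the function $\bar w$ is a positive smooth multiple of $g_4(\tau,\cdot)$, up to $O(\ell)$. For small $\ell$, Proposition 4.2 therefore gives
$$\langle\hat H\rangle\ge c\lambda q+(1-C\varepsilon)\langle H+W+E\rangle ,\qquad c>0.\tag{5.2}$$
In particular $\mathcal Z\lesssim\langle\hat H\rangle$. So the bounds of Proposition 4.2 become form bounds relative to $\hat H$, and by density they hold on $\mathcal D$. Put
$$|u|=\langle u,\hat Hu\rangle^{1/2},\qquad|u|_r=\sum_{j\le r}E^{-j}|H^ju| .$$

**Lemma 5.1.** *Let $B=D\hat H-(E'/E)\hat H$. Then*
$$\pm B\lesssim(1+|\ell'|/\ell)\hat H,\qquad\text{and}\qquad B\le C\hat H\ \text{ where }\ell'\le0.\tag{5.3}$$
*For $i+j\ge1$ put $e=j$ if $i=0$, and $e=i+j-1$ otherwise. Then*
$$|\langle u,\operatorname{ad}_H^j(D^i\hat H)\,v\rangle|\lesssim\ell^{-e-0}|u|\,|v|_e .\tag{5.4}$$

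*Proof.* The operation $D$ is the slow derivative plus $(\ell'/\ell)\,\ell\partial_\ell$, and the slow derivative commutes with $\ell\partial_\ell$. The slow derivatives of $H$, $W$ and $K$ are form bounded by $C\hat H$.

For $\ell\partial_\ell K^\tau_1$ we have $\bar w=O(\ell)$, because $\int\partial_\tau\theta_{\tau,\ell}\,dt=1$ for all $\ell$. Hence $\pm\ell\partial_\ell K^\tau\lesssim\varepsilon\hat H$, which absorbs the factor $\ell'/\ell=O(\ell^{-0})$. Further, $0\le\ell\partial_\ell W\lesssim W$, and $E\le(1+C\varepsilon)\hat H$ by (5.2). If $\ell'\le0$, then $\ell'\partial_\ell W\le0$ and $E'\ge0$. These facts give (5.3).

The contributions of $H$, $W$ and $E$ to (5.4) are $O(\ell^{-0}|u||v|)$, by Section 2.1. For $K$, use $i\operatorname{ad}_HA=\partial_\tau A-\dot A$. We obtain terms $\ell^{-\alpha-0}\lambda^\nu A$, where $A$ carries $\alpha\le j$ fast and $\beta$ slow derivatives, with $\alpha+\beta\le i+j$.

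If $\beta\le2$, Proposition 4.2 and polarization give $\lambda^\nu|\langle u,Av\rangle|\lesssim|u||v|$, and $\alpha\le e$. If $\beta\ge3$, then (3.3), (4.1) and $\|u\|\lesssim\ell^{1/2}|u|$ give
$$\lambda^\nu|\langle u,Av\rangle|\lesssim\ell^{-2-0}\|u\|\,\|\lambda\Lambda^{m+\beta-2}v\|\lesssim\ell^{-21/20-\eta(\beta-2)-0}|u||v|_{\beta-2}\lesssim\ell^{-(\beta-1)}|u||v|_{\beta-2}.$$
Since $\alpha+\beta-1\le e$, this proves (5.4). ∎

**Theorem 5.2 (A priori estimate).** *Let $n\in\mathbb N$ and $0<\eta\le\delta$. At scales below some $\ell_{n,\eta}>0$, independent of $\lambda$, there is a continuous quadratic form $\mathcal N$ on $\mathcal D$ with*
$$\|\Lambda^n\psi\|^2\lesssim\ell^{-2\eta n}\mathcal N(\psi).$$
*It depends only on the germ of the path and on the data near the strip. Over a bounded time interval, $\mathcal N(\psi(\tau))$ grows at most by a constant factor in each of the following cases:*

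- *the evolution is forward in time and $\ell'\le0$;*
- *the evolution is in either direction and $\int|\ell'|/\ell\,d\tau$ is bounded.*

*Proof.* Put $\psi_k=\nabla^k\psi$ and $N_n=\max_{k\le n}E^{-k}|\psi_k|$. Differentiating the equation gives
$$i\psi_{k+1}=\hat H\psi_k+f_k,\qquad f_k=\sum_{i=1}^k\binom ki(D^i\hat H)\psi_{k-i}.\tag{5.5}$$
This recursion determines every $\psi_k$ from the vector $\psi$ at the same time.

*Step 1: an elliptic estimate.* We claim that
$$|\psi_k|_r\lesssim E^kN_{k+r}.\tag{5.6}$$
We use induction on $k+r$ and, for fixed $k+r$, on $r$. The case $r=0$ is trivial.

Apply $H^r$ to (5.5) and pair with $H^r\psi_k$. Commute by means of $H^rA=\sum_j\binom rj\operatorname{ad}^j_H(A)H^{r-j}$. Use (5.4), the identity $\ell^{-1}=\ell^\eta E$, and $|\langle u,Hv\rangle|\lesssim|u||v|$. After division by $E^r|H^r\psi_k|$ we find
$$E^{-r}|H^r\psi_k|\lesssim E^{-1}|\psi_{k+1}|_{r-1}+\ell^{\eta-0}|\psi_k|_r+\ell^{-0}\sum_{i=1}^kE^{i-1}|\psi_{k-i}|_{r+i-1}.$$
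The induction hypothesis bounds the first and last terms, as well as $|\psi_k|_{r-1}$. The middle term is absorbed for small $\ell$. This proves (5.6).

*Step 2: an energy identity.* By (5.5),
$$\frac d{d\tau}|\psi_k|^2=\langle\psi_k,(D\hat H)\psi_k\rangle-2\operatorname{Re}\langle\psi_{k+1},f_k\rangle .$$
Put $\mathcal E_k=|\psi_k|^2+2\operatorname{Re}\langle\psi_k,f_k\rangle$. The term of $\nabla f_k$ which contains $\psi_k$ is $k(D\hat H)\psi_k$. Hence, with combinatorial constants $c_{k,i}$,
$$\mathcal E_k'=(2k+1)\langle\psi_k,(D\hat H)\psi_k\rangle+\sum_{i=2}^{k+1}c_{k,i}\operatorname{Re}\langle\psi_k,(D^i\hat H)\psi_{k+1-i}\rangle .$$
By (5.4) and (5.6), the sum is $O(\ell^{\eta-0}E^{2k}N_k^2)$, and $\mathcal E_k-|\psi_k|^2=O(\ell^{-0}E^{2k-1}N_k^2)$.

Define $\mathcal N=\sum_{k\le n}E^{-2k-1}\mathcal E_k$. Then $\mathcal N\simeq N_n^2/E$, and
$$\mathcal N'=\sum_{k\le n}(2k+1)E^{-2k-1}\langle\psi_k,B\psi_k\rangle+O(\mathcal N).$$
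The growth bounds follow from (5.3) and Gronwall's lemma. Finally, (5.6) gives $\|H^n\psi\|\lesssim E^{-1/2}|H^n\psi|\lesssim E^n\mathcal N^{1/2}$. ∎

## 6. Removal of the cutoff

### 6.1 The limit

A *section* is the germ of a temporal function at one of its level sets, modulo additive constants. Any two disjoint sections occur in a common temporal function. Indeed, let $t$ represent the earlier one and $t'$ the later one. Take $(1-u)t+u(t'+c)$, where $u$ is a monotone function of $t$ rising from $0$ to $1$ between them, and $c$ is large.

A *step* is a passage from one section to another, forward or backward. It runs along such a temporal function, with a stable interaction that equals $V$ near both ends. A *route* $\rho$ is a finite sequence of consecutive steps. Let $U_a(\rho)$ be the product of the propagators (5.1) of its steps, taken at the constant scale $\ell=a$.

For a section $C=\{t=0\}$ and a small $\tau_0<0$, let $J_{C,a}$ be the propagator for $V$ from $\tau_0$ to $0$ along the path
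$$\ell_a(\tau)=a\,\vartheta(e^{1/\tau}/a).$$
Here $\vartheta$ is smooth and nondecreasing, with $\vartheta(x)=1$ for $x\le\frac12$ and $\vartheta(x)=x$ for $x\ge2$. The scale decreases along this path and equals $a$ near $\tau=0$. It is independent of $a$ where $e^{1/\tau}\ge2a$. We call the remaining part, on which $\ell\simeq a$, the *final stretch*.

**Proposition 6.1.** *For a route $\rho$ from $C$ to $C'$, the strong limit*
$$\mathcal U(\rho)=\lim_{a\to0}J_{C',a}^*\,U_a(\rho)\,J_{C,a}$$
*exists and is unitary. It is multiplicative under composition of routes. It does not change if the temporal function of a step is replaced by another with the same end sections. A change of $N$, $W$, $\tau_0$ or $\omega$ amounts to composing with unitaries attached to the sections.*

*If $|\tau_0|$ is small enough, the error on vectors in $\mathcal D$ is $O(a^{N-5})$, uniformly in $\lambda$.*

*Proof.* Start with $\psi\in\mathcal D$. Evolution over a compact range of scales preserves $\mathcal D$, so we can apply Theorem 5.2 for every $n$ and $\eta$. The form $\mathcal N$ is the same on both sides of each junction. We conclude that the evolved vector is *regular*, meaning that
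$$\|\Lambda^r\psi(\tau)\|=O(\ell^{-0})\quad\text{for all }r.$$
This holds along $J_{C,a}$, along the route, and along the final stretch of $J_{C',a}$ traversed backwards.

Let $x$ be a parameter on which a propagator $U$ depends, with generator $\mathcal G=K+W$. For a symmetric family $G(\tau)$, differentiation in $\tau$ gives
$$\partial_xU(\tau_2,\tau_1)+iG(\tau_2)U(\tau_2,\tau_1)-iU(\tau_2,\tau_1)G(\tau_1)=i\int_{\tau_1}^{\tau_2}U(\tau_2,\tau)\,\mathcal R\,U(\tau,\tau_1)\,d\tau,\tag{6.1}$$
where $\mathcal R=\partial_\tau G-\partial_x\mathcal G+i[\mathcal G,G]$.

Take $x=a$ and $G=(\partial_a\ell)K^\ell$. By (2.2), $\mathcal R$ consists of the terms containing $W$ and of commutators of total order $\nu+\nu'>N$. By (3.3) and $\delta R\ge N+1$, on regular vectors we have
$$\|\mathcal R\psi\|=O(\ell^{N-5-0}).\tag{6.2}$$
Outside the route and the two final stretches, $\mathcal R=0$. The boundary terms in (6.1) cancel at the junctions and vanish at $\tau_0$. Hence
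$$\|\partial_a\big(J_{C',a}^*U_a(\rho)J_{C,a}\psi\big)\|=O(a^{N-5-0}),$$
and the limit exists. The reversed route gives convergence of the adjoints, so the limit is unitary. Multiplicativity holds already for the approximants.

A bound $O(a^{N-5})$ for the error uses Theorem 5.2 for only one pair $(n,\eta)$. It is therefore uniform in $\lambda$ if the initial scale is below $\ell_{n,\eta}$.

Now let $t_0,t_1$ be two temporal functions for one step. After composing them with monotone functions of slope one near the ends, we may assume that they coincide near both ends. Use (6.1) for $t_s=(1-s)t_0+st_1$, with $x=s$ and $G=K^s$. Then $G$ vanishes at the ends and (6.2) holds again. So the two limits agree.

Finally, mark a second regularization by a prime. On regular vectors the two generators differ by $O(\ell^{37})$. Fix $a$, and let $b\in[a/2,a]$. The parts of $J_{C,b}$ and $J'_{C,b}$ with $e^{1/\tau}\ge2a$ do not depend on $b$. By Duhamel's formula, the remaining parts cancel in $J'^*_{C,b}J_{C,b}\psi$ up to $O(a^{37})$. Thus $J'^*_{C,a}J_{C,a}$ converges strongly, and by symmetry so does its adjoint. Duhamel's formula along $\rho$ shows that these unitary limits intertwine $\mathcal U(\rho)$ and $\mathcal U'(\rho)$. ∎

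### 6.2 Proof of the Main Theorem

Fix a section $C$. Given an admissible $F$, choose sections $C_-$ and $C_+$ with $C$ and $\operatorname{supp}F$ between them. Let $\rho_F$ go from $C$ back to $C_-$ with interaction $V$, forward to $C_+$ with $V+F$, and back to $C$ with $V$. We define
$$S_V(F)=\mathcal U(\rho_F).\tag{6.3}$$
A step can be subdivided at any level set of its temporal function, and by Proposition 6.1 that function is arbitrary. So (6.3) does not depend on $C_\pm$, and $S_V(0)=1$.

**S4.** A change of $C$ conjugates all $S_V(F)$ by the unitary of a connecting route. The other assertions are contained in Proposition 6.1.

**S3.** The approximants are strongly continuous in $F$, and the convergence is uniform on compact smooth families.

**S1.** Choose a temporal function for the middle step with a level set that has $\operatorname{supp}F_1$ in its future and $\operatorname{supp}F_3$ in its past. For small $a$, the propagator of this step factorizes as $U^{\rm late}U^{\rm early}$. The first factor does not depend on $F_3$, and the second does not depend on $F_1$. So S1 holds exactly for the approximants.

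**S2.** We may take $\lambda=1$. Put $V_s=V+F^{s\varphi_0}$ for $0\le s\le1$. These interactions are stable, and $\partial_sV_s=\varphi_0V_s'+\varphi\Box\varphi_0$. Write $\theta=\theta_{\tau,a}$. Subtract the formal field equation for the interaction $\theta V_s$ and the test function $\theta\varphi_0$. This shows that $i(\partial_s\mathbf S(\theta V_s))\mathbf S(\theta V_s)^{-1}$ is the advanced series whose distinguished vertex is
$$\theta(1-\theta)\varphi_0V_s'-\varphi\,[\Box,\theta]\varphi_0 .$$
This vertex is supported in the strip, and after rescaling it carries at least a factor $a^{1/2}$. Let $G$ be the sum of the terms with at most $N$ vertices. Lemma 3.3 applies to it as before, and $G=0$ at $C_\pm$.

Multiply both $V+F$ and $\varphi_0$ by a formal parameter. Every vertex then has degree between $1$ and $5$, and (2.2) holds degree by degree. Terms of degree at most $N$ are not affected by the truncation, so they cancel in $\mathcal R$. Apart from the terms containing $W$, every remaining term has $\nu>N/5\ge8$ vertices. It is $O(a^{\nu-6})$ on regular vectors. By (6.1), the limit does not depend on $s$.

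**S5.** We use a deformation argument as in [23]. Identify neighbourhoods of $\Sigma$ and $\Sigma'$ by the given diffeomorphism and Gaussian normal coordinates. Let $K_1\subset D(B)$ be a compact neighbourhood of $K$. For small $r$, the two metrics and the two interactions agree near $J(K_1)\cap\{|t|\le r\}$. Join the past of $M$ to the future of $M'$ by interpolating metrics and interactions convexly in $|t|<r/2$. The result $M''$ is globally hyperbolic and carries a stable interaction.

The past set $\{t<-r/2\}\cup I^-(K_1)$ is common to $M$ and $M''$. It contains a Cauchy surface with $K$ in its past. So $C$, $C_-$ and $C_+$ can all be chosen in this set. With the Hadamard state transported by its Cauchy data, the operators (6.3) on $M$ and $M''$ then coincide for all $F$ supported in $K$. The same argument, with a common future set, compares $M''$ and $M'$. Now apply S4.

**S6.** By S4 we may take $N\ge4n+9$, and place $C$ and the whole path of $J_{C,a}$ inside the slab. All routes can be taken inside the slab as well. Let $\theta_0$ be the cutoff function at the start of the path. Let $\psi_\lambda$ be the order $N$ truncation of $\mathbf S(\lambda\theta_0\chi V)\Omega$, normalized, where $\Omega$ is the Fock vacuum. These vectors are bounded in $\mathcal D$.

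Put $a=\lambda^{1/4}$. By Proposition 6.1, the expectation value of the given product in $\psi_\lambda$ is
$$\Big\langle J_{C,a}\psi_\lambda,\ \prod_jU_a(\rho_{F_j})^{\pm1}J_{C,a}\psi_\lambda\Big\rangle+O(\lambda^{(N-5)/4}).$$
Solve (5.1) to order $N$ in $\lambda$. By (3.3), the coefficient of $\lambda^k$ is $O(a^{-2k-0})$ in every norm $\|\Lambda^r\cdot\|$. Since $W$ carries the factor $\lambda^{N+1}$, Duhamel's formula bounds the remainder by $O((\lambda a^{-2-0})^{N+1})$.

Up to order $N$, the propagator between two cutoffs $\theta_1,\theta_2$ is $\mathbf S(\lambda\theta_2\chi V)\mathbf S(\lambda\theta_1\chi V)^{-1}$, by (2.1), and likewise with $F_j$ added. The intermediate factors cancel. The resulting series does not depend on $a$, and it is the right side of S6. Both errors are $O(\lambda^{n+1})$. We take for $\Omega_\lambda$ the image of $\psi_\lambda$ under the unitary of S4. ∎

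*Proof of Corollary 2.1.* Write the spacetime as $\mathbb R\times\Sigma$, with $\Sigma$ open in a closed surface $\bar\Sigma$. Exhaust $\Sigma$ by relatively compact open sets $B_n$. Extend $\beta$, $\gamma_t$ and $V$ from $\mathbb R\times\bar B_n$ to $\mathbb R\times\bar\Sigma$, keeping $V$ stable. This gives spatially compact spacetimes $M_n$.

The Cauchy development of $\{0\}\times B_n$ is the same in $M_n$, in $M_{n+1}$ and in the original spacetime, and these developments exhaust the latter. Choose an exhausting sequence of compact sets $K_n$ in them. By S5, the von Neumann algebra of $K_n$ in $M_n$ embeds normally in that of $K_{n+1}$ in $M_{n+1}$, preserving the $S_V(F)$. The inductive limit has the stated properties. ∎

**Remark 6.2 (The theory interacts).** For a generalized free field, the group commutator of two $S$-matrices with linear sources is a multiple of the identity. Let $F_j=f_j\varphi$, where $f_1,f_2\ge0$ are concentrated near two nearby timelike separated points, with $f_1$ later. At order $\lambda^3$, the formal group commutator contains a nonzero multiple of
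$$\int g_4\,(\Delta_Af_1)(\Delta_Rf_2):\!\varphi^2\!:\ .$$
Its coefficient function has a fixed sign and does not vanish identically. Conjugation by a suitable third linear source therefore changes the expectation value at order $\lambda^5$. By S6, the actual group commutator is not a multiple of the identity for small $\lambda>0$.

## 7. Conclusions

The local $S$-matrices of $\varphi^4_3$ exist as unitary operators on generic three-dimensional spacetimes, and renormalized perturbation theory is their asymptotic expansion. The proof uses four ingredients:

- Finitely many orders of the Epstein–Glaser construction supply all counterterms.
- Superrenormalizability makes the curvature of the truncated connection small.
- The positive quartic term gives the form bound (5.2).
- The slow variation of the background turns this bound into control of all moments of the energy.

The effective Hamiltonians $K+W$ play the role of Wilson's effective potentials, with unitary transport in place of integration over short-distance modes.

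Several questions are not settled here. We have not proved the time-slice axiom or a microlocal spectrum condition for the interacting fields. The comparison S5 requires the two Cauchy surfaces to be diffeomorphic; removing this condition would also cover surfaces of infinite genus. On Minkowski space, it remains to identify our net with the one reconstructed from the Euclidean measure. In four dimensions the perturbative orders gain no power of $\ell$, and the method does not apply.
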